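\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}

\begin{document}

\title[Griffiths' conjecture for globally generated bundles]{Matrix-valued Segre forms and Griffiths' conjecture for globally generated bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Griffiths' conjecture fails for globally generated bundles. Every projective manifold of dimension $n\geq2$ carries, in every sufficiently large rank, an ample and globally generated vector bundle with no Griffiths positive metric. On $\PP^n$, a random cokernel of $\OO(-d)^{\oplus n}\to\OO^{\oplus N}$ is such a bundle for suitable $d$ and $N$. These bundles are metrically rigid: their only Griffiths semipositive metrics are the quotients of constant metrics on $\OO^{\oplus N}$. The obstruction is a closed matrix-valued analogue of the first Segre form.
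\end{abstract}
\maketitle

\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Let $X$ be a projective manifold, $E$ a holomorphic vector bundle on $X$, and $P(E^*)$ the bundle of lines in $E^*$. We are concerned with three properties of $E$:
\begin{description}
\item[P1)] $E$ is globally generated, that is, a quotient of a trivial bundle;
\item[P2)] $E$ is ample, that is, $\OO_{P(E^*)}(1)$ is an ample line bundle;
\item[P3)] $E$ has a smooth Hermitian metric of positive Griffiths curvature.
\end{description}
Property {\bf P3)} implies {\bf P2)}, and Griffiths \cite{Gr} asked for the converse. Kobayashi \cite{Ko} showed that {\bf P2)} is equivalent to the existence of a negatively curved Finsler metric on $E^*$. So the problem is whether such a metric can be chosen Hermitian. This is possible on curves \cite{Um,CF}, and in every dimension Berndtsson \cite{Be} proved that {\bf P2)} makes $E\otimes\det E$ Nakano positive.

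The conjecture was disproved in 2026. Du and Xie \cite{DX1} found an ample bundle of rank two on an abelian surface with no Griffiths semipositive metric. Liu and Wan \cite{LW} found ample bundles on the Hirzebruch surfaces which do not even have a Finsler metric of semipositive Kobayashi curvature. Further rank two counterexamples on $\PP^1\times\PP^1$ are given in \cite{OA}.

The bundles of \cite{DX1,LW} cannot be globally generated, because {\bf P1)} provides semipositive metrics, namely the quotients of constant metrics on the trivial bundle. The globally generated case is also the one closest to Griffiths' own results. Under {\bf P1)} there is a morphism from $P(E^*)$ to a projective space. If it is an immersion, the quotient metrics are positive \cite{Gr}, whereas {\bf P2)} says that it is finite. To our knowledge, the following question has remained open.

\smallskip
\emph{Does every ample and globally generated vector bundle admit a Griffiths positive metric?}
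\smallskip

We prove that the answer is negative on every projective manifold of dimension $n\geq2$ (Theorem \ref{main} and Corollary \ref{cor}). Consider
\begin{equation}\label{seq}
0\longrightarrow\OO_{\PP^n}(-d)^{\oplus n}\longrightarrow\OO_{\PP^n}^{\oplus N}\longrightarrow E\longrightarrow0,\qquad C\log d\leq N\leq d+1,
\end{equation}
where $C$ depends only on $n$ and the first map is a Gaussian random matrix of forms. With probability exponentially close to one, $E$ is ample and \emph{every} Griffiths semipositive metric on $E$ is the quotient of a constant metric on $\OO^{\oplus N}$. The same holds for the pull-back of $E$ by any finite surjective morphism. Thus the semipositive metrics of an ample bundle can form a finite-dimensional family, no member of which is positive at any point.

Section 1 fixes the notation and contains two elementary lemmas on kernel bundles. Bundles with resolutions similar to \eqref{seq} go back to Gieseker \cite{Gi}.

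In Section 2 we construct the obstruction. In a special case it resembles a construction of Feng, Liu and Wan \cite{FLW}. They split the curvature of the tautological bundle into a horizontal and a vertical part, and integrate its powers along the fibres. This gives closed Segre forms whose sign is read off from the horizontal part (see also \cite{Mo,Gu} for Hermitian metrics). One can insert the matrix weight $ff^*$, $[f]\in P(E^*)$, into this integral. For the kernel of a map onto a line bundle the result is still closed, and it equals the Demailly--Skoda combination \cite{DS} of the curvature and its trace. Our main step is to extend this closed form to kernels of higher corank, which, unlike the former, can have ample duals.

In Section 3 we show that the extended form remains positive, in a suitable sense, for a random kernel. The reason is that a random linear system of dimension $N\gg\log d$ has almost the same jets as the complete one, in the spirit of the Johnson--Lindenstrauss lemma \cite{JL}.

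In Section 4 we prove the rigidity by pairing this form with the complex Hessian of an arbitrary metric. Deducing metric rigidity from an integral over null directions of the curvature is an idea of Mok \cite{Mok}, in the setting of locally symmetric spaces. The linearity of the curvature condition in the dual metric is also the basis of the convex duality in \cite{DX2}.

\section{Notation and basic facts}

All manifolds are connected, all metrics are smooth, and Hermitian forms are linear in the first variable. Let $(F,g)$ be a Hermitian holomorphic bundle with Chern connection $\nabla$ and curvature $R=\sum R_{k\bar l}\,dz^k\wedge d\bar z^l$. Put $R(\xi,f)=\sum g(R_{k\bar l}f,f)\xi^k\bar\xi^l$. The metric is Griffiths seminegative if $R(\xi,f)\leq0$ for all $\xi,f$; equivalently, the dual metric on $F^*$ is Griffiths semipositive. For a local holomorphic section $f$,
\begin{equation}\label{levi}
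\p_\xi\p_{\bar\xi}\,g(f,f)=|\nabla_\xi f|_g^2-R(\xi,f),\qquad \p_\xi\p_{\bar\xi}:=\sum\xi^k\bar\xi^l\p_k\p_{\bar l}.
\end{equation}

Let $r$ be the rank of $F$, let $\pi:P(F)\to X$ be the projection, and let $\Xi=\frac{\sq}{2\pi}\p\bp\log g(f,f)$ be the Chern form of $\OO_{P(F)}(1)$. We shall use the decomposition (see \cite{Ko} and \cite[\S1]{FLW})
\begin{equation}\label{split}
\Xi=-\frac1{2\pi}\Psi+\omega_{FS}.
\end{equation}
Here $\Psi=\sq\,g(Rf,f)/g(f,f)$ is the Kobayashi curvature, which is horizontal. The form $\omega_{FS}$ is vertical and gives each fibre volume one. The first Segre form is $s_1(F,g)=\pi_*\Xi^r$.

Our bundles arise as follows. Let $L$ be a Hermitian line bundle on an $n$-dimensional manifold, with positive curvature form $\omega=\sq\sum\omega_{k\bar l}\,dz^k\wedge d\bar z^l$. Let $Q=L^{\oplus\rho}$, and let $V$ be a Hermitian vector space of dimension $N$, also regarded as a trivial bundle. For a surjective holomorphic map $\sigma:V\to Q$ put
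\[
F=\ker\sigma,\qquad E=F^*,\qquad r=N-\rho .
\]
Then $E$ is a quotient of $V^*$. We write $D=\sum dz^k\otimes D_k$ for the $(1,0)$-part of the Chern connections of $Q$ and of the associated bundles. Since $\sigma$ is holomorphic,
\begin{equation}\label{comm}
\sq\,\bp D\sigma=\omega\,\sigma,\qquad D_k(\sigma^*)=0,\qquad D_k\big((D_l\sigma)^*\big)=-\omega_{k\bar l}\,\sigma^*.
\end{equation}
The second fundamental form of $F\subset V$ is
\[
\theta:TX\otimes F\to Q,\qquad \theta(\xi,f)=-(D_\xi\sigma)f .
\]
It equals $\sigma(\p_\xi\hat f)$ for any local section $\hat f$ of $F$ through $f$. We write $\theta_k=\theta(\p_k,\cdot)$.

\begin{defn}
The map $\sigma$ is \emph{regular} at $x$ if
\[
J=(\sigma,D\sigma):V\longrightarrow Q\oplus(T^*X\otimes Q)
\]
is surjective at $x$. In that case $(\theta_1,\dots,\theta_n):F_x\to Q_x^{\oplus n}$ is surjective.
\end{defn}

Now let $g$ be any Hermitian metric on $F$. The formula $\tau(\xi,f)=\p_\xi\hat f-\nabla_\xi\hat f$ defines a smooth bundle map $\tau:TX\otimes F\to V$ with $\sigma\tau=\theta$. Choose a smooth function $G$ with values in the Hermitian endomorphisms of $V$ such that $\langle Gf,f'\rangle=g(f,f')$ on $F$.

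\begin{lemma}\label{l.levi}
Let $f\in F_x$ and $\xi\in T_xX$ satisfy $\theta(\xi,f)=0$. Then $\tau(\xi,f)\in F_x$ and
\[
\langle(\p_\xi\p_{\bar\xi}G)f,f\rangle=|\tau(\xi,f)|_g^2-R(\xi,f).
\]
\end{lemma}
\begin{proof}
Let $\hat f$ be a local holomorphic section of $F$ through $f$. By assumption $\p_\xi\hat f(x)\in F_x$. After subtracting a holomorphic section of $F$ that vanishes at $x$, we may suppose $\p_\xi\hat f(x)=0$. Then $\nabla_\xi\hat f=-\tau(\xi,f)$ and $\p_\xi\p_{\bar\xi}\langle G\hat f,\hat f\rangle=\langle(\p_\xi\p_{\bar\xi}G)f,f\rangle$ at $x$. Now apply \eqref{levi}.
\end{proof}

\begin{lemma}\label{l.ample}
Let $Q=\OO_{\PP^n}(d)^{\oplus n}$ and $N\leq d+1$. There is a proper algebraic subset of $\operatorname{Hom}(V,H^0(\PP^n,Q))$ outside which $E$ is ample whenever $\sigma:V\to Q$ is surjective.
\end{lemma}
\begin{proof}
The bundle $\OO_{P(F)}(1)$ is the pull-back of $\OO(1)$ by $P(F)\to P(V)$, and the fibre over $[v]$ is the zero set of $\sigma v$. So it suffices that all these zero sets be finite.

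Let $B\subset H^0(\PP^n,Q)$ be the set of tuples $(P_1,\dots,P_n)$ with infinitely many common zeros. For such a tuple there is an $i$ such that $\{P_1=\dots=P_{i-1}=0\}$ has pure dimension $n-i+1\geq1$ and $P_i$ vanishes on one of its components. Any $d+1$ distinct points impose independent conditions on forms of degree $d$. Hence, for fixed $P_1,\dots,P_{i-1}$, the form $P_i$ lies in a finite union of linear subspaces of codimension at least $d+1$. It follows that $\operatorname{codim}B\geq d+1$.

The set $\{(\sigma,[v]):\sigma v\in B\}$ therefore has codimension at least $d+1>\dim P(V)$. Its projection to the space of maps $\sigma$ is not dominant.
\end{proof}

\section{Matrix-valued Segre forms}

We begin with the case in which $\sigma^*$ is an isometric embedding. It will serve as the model for everything that follows.

\begin{lemma}\label{l.model}
Suppose $\sigma\sigma^*=\Id$. Then $\sigma$ is regular, and the closed $\operatorname{End}(V)$-valued form $S=\omega\,\Id+\sq\,\p\bp(\sigma^*\sigma)$ equals $\sq\sum S_{k\bar l}\,dz^k\wedge d\bar z^l$ with
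\begin{equation}\label{model}
S_{k\bar l}=\omega_{k\bar l}(\Id-\sigma^*\sigma)+(D_l\sigma)^*D_k\sigma .
\end{equation}
If moreover $\rho=1$ and $F$ has the induced metric $g$, then
\begin{equation}\label{segre}
S=2\pi(r+1)\,\pi_*\Big(\frac{ff^*}{|f|^2}\,\Xi^r\Big).
\end{equation}
In particular $\tr S=2\pi(r+1)s_1(F,g)$ in this case.
\end{lemma}
\begin{proof}
Differentiating $\sigma\sigma^*=\Id$ twice and using \eqref{comm}, we get
\begin{equation}\label{orth}
(D_k\sigma)\sigma^*=0,\qquad D_k\sigma(D_l\sigma)^*=\omega_{k\bar l}\,\Id .
\end{equation}
So $JJ^*$ is invertible. Formula \eqref{model} follows from $\p_{\bar l}(\sigma^*\sigma)=(D_l\sigma)^*\sigma$ and \eqref{comm}.

Let $\rho=1$. At a unit vector $f\in F_x$ we have $\Psi=-\sq\,a\wedge\bar a$, where $a=(D\sigma)f$ in a unitary frame of $L$. By \eqref{split},
\begin{equation}\label{avg}
\pi_*\Big(\frac{ff^*}{|f|^2}\,\Xi^r\Big)(x)=\frac r{2\pi}\int_{P(F_x)}(\sq\,a\wedge\bar a)\otimes ff^*\;\omega_{FS}^{r-1}.
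\end{equation}
For $T\in\operatorname{End}(F_x)$, the average of $\langle Tf,f\rangle ff^*$ over unit vectors is $(T+\tr T\cdot\Id_{F_x})/(r(r+1))$. We apply this to $T=(D_l\sigma)^*D_k\sigma$, whose trace is $\omega_{k\bar l}$ by \eqref{orth}, and obtain \eqref{segre}.
\end{proof}

Formula \eqref{avg} shows that $S$ is an average of forms $(\sq\,a\wedge\bar a)\otimes ff^*$ in which the section $\sigma f$ vanishes to second order along $\ker a$. These are directions to which Lemma \ref{l.levi} applies.

The fibre integral \eqref{segre} is closed because its integrand is pulled back from a form of top degree on $P(V)$. That reason disappears when $\rho>1$. What survives is the equation $\sigma\,\p(\sigma^*\sigma)=D\sigma$, and we now solve its analogue for any regular $\sigma$. The construction is local.

\begin{thm}\label{t.form}
To every regular $\sigma$ one can associate a smooth function $U_\sigma$, with values in the Hermitian endomorphisms of $V$, such that the closed form
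\[
S_\sigma=\omega\,\Id+\sq\,\p\bp U_\sigma
\]
satisfies
\begin{equation}\label{support}
\sigma S_\sigma=0,\qquad D\sigma\wedge S_\sigma=0 .
\end{equation}
It has the following further properties.
\begin{enumerate}
\item[(a)] $S_\sigma(x)$ depends only on the $3$-jet of $\sigma$ and on a finite jet of the metric of $L$ at $x$, and does so continuously.
\item[(b)] If $\iota:V_0\to V$ is an isometric embedding and $\sigma=\sigma'\iota^*$, then $U_\sigma=\iota U_{\sigma'}\iota^*$.
\item[(c)] If $\sigma\sigma^*=\Id$, then $U_\sigma=\sigma^*\sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $J^+=J^*(JJ^*)^{-1}$, and let $\beta:Q\to V$ be its restriction to the first summand. Then $\sigma\beta=\Id$ and $(D_k\sigma)\beta=0$. Put
\[
\gamma=\sigma\sigma^*,\qquad Y_0=\gamma\beta^*,\qquad Y_k=D_kY_0-D_k\sigma,
\]
and consider the bundle map
\[
Y=(Y_0,\,DY_0-D\sigma):V\longrightarrow Q\oplus(T^*X\otimes Q).
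\]
We claim that $YJ^*$ is Hermitian. By the choice of $\beta$,
\[
Y_0\sigma^*=\gamma,\qquad Y_0(D_l\sigma)^*=0 .
\]
Apply $D_k$ to these identities. By \eqref{comm} and $D_k\gamma=(D_k\sigma)\sigma^*$, we find
\[
Y_k\sigma^*=0,\qquad Y_k(D_l\sigma)^*=\omega_{k\bar l}\,\gamma-D_k\sigma(D_l\sigma)^* .
\]
In coordinates with $\omega_{k\bar l}=\delta_{kl}$ at a given point, these four expressions are the blocks of $YJ^*$. They form a Hermitian matrix, which proves the claim.

Define
\begin{equation}\label{U}
U_\sigma=J^+Y+(J^+Y)^*-J^+(YJ^*)(J^+)^* .
\end{equation}
This is Hermitian. Since $JJ^+=\Id$ and $JY^*=YJ^*$, we have $JU_\sigma=Y$. That is, $\sigma U_\sigma=Y_0$ and $(D\sigma)U_\sigma=DY_0-D\sigma$. Hence
\[
\sigma\,\p U_\sigma=D(\sigma U_\sigma)-(D\sigma)U_\sigma=D\sigma .
\]
Applying $\sq\,\bp$ gives $-\sigma\sq\,\p\bp U_\sigma=\omega\sigma$, which is $\sigma S_\sigma=0$. Applying $D$ to the last equation and using $\p S_\sigma=0$ gives $D\sigma\wedge S_\sigma=0$.

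The right side of \eqref{U} is a smooth function of the derivatives of $\sigma$ of order at most two, of their conjugates, and of a finite jet of the metric. As $\sigma$ is holomorphic, $\p\bp$ raises these orders by at most one. This proves (a). Property (b) is immediate from \eqref{U}. In the situation of (c), \eqref{orth} gives $\beta=\sigma^*$ and $Y=(\sigma,0)$, so each of the three terms in \eqref{U} equals $\sigma^*\sigma$.
\end{proof}

\section{Positivity for random kernels}

In analogy with \eqref{avg}, we make the following definition.

\begin{defn}\label{d.pos}
A pair $(a,f)\in T_x^*X\times V$ is \emph{admissible} if $a\neq0$, $f\in F_x$, and $(D\sigma)f=a\otimes q$ for some $q\in Q_x$. We then write
\[
[a,f]=(\sq\,a\wedge\bar a)\otimes ff^* .
\]
We call $S_\sigma$ \emph{positive} at $x$ if, for every admissible pair $(a,f)$ at $x$, there is $\varepsilon>0$ such that $S_\sigma(x)-\varepsilon[a,f]$ is a finite sum of forms $[a',f']$ with $(a',f')$ admissible.
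\end{defn}

In the rest of this section the base is $\PP^n$, the bundle $L=\OO(d)$ has the Fubini--Study metric, and $\rho=n$. Give the forms of degree $d$ the unitarily invariant inner product whose orthonormal bases $(P_i)$ satisfy $\sum|P_i(Z)|^2=|Z|^{2d}$. This makes $\mathcal W=H^0(\PP^n,Q)$ a Hermitian vector space, and the evaluation map $\mathrm{ev}:\mathcal W\to Q$ satisfies $\mathrm{ev}\,\mathrm{ev}^*=\Id$.

For $u\in U(n+1)$ we use the coordinates $z\mapsto[u(1,z/\sqrt d)]$, and represent a form $P$ by the function $P(u(1,z/\sqrt d))$. The metric of $L$ becomes $e^{-\varphi_t}$, where
\[
t=1/d,\qquad \varphi_t=t^{-1}\log(1+t|z|^2).
\]
This family extends smoothly to $t=0$, with $\varphi_0=|z|^2$. At $z=0$ we have $\varphi_t=0$, $D=\p$ and $\omega_{k\bar l}=\delta_{kl}$.

Write $\sigma(z)=\sum\sigma_\mu z^\mu$ with $\sigma_\mu:V\to\C^n$, and put
\[
\mathcal J=\bigoplus_{|\mu|\leq3}\C^n,\qquad j=(\sigma_\mu)_{|\mu|\leq3}:V\to\mathcal J,\qquad \Gamma(u)=jj^*.
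\]
For $\sigma=\mathrm{ev}$, the expansion of $(1+t|z|^2)^{d}$ shows that $\Gamma(u)$ is the diagonal matrix
\[
\Gamma_t=\bigoplus_{|\mu|\leq3}c_\mu(t)\,\Id,\qquad c_\mu(t)=\frac1{\mu!}\prod_{0\leq i<|\mu|}(1-it).
\]
We use this formula also for $t=0$.

\begin{lemma}\label{l.local}
There is $\delta=\delta(n)>0$ with the following property. If $1/d\leq\delta$ and $\|\Gamma(u)-\Gamma_0\|\leq\delta$, then $\sigma$ is regular and $S_\sigma$ is positive at the origin of the coordinates given by $u$.
\end{lemma}
\begin{proof}
For small $\delta$ the matrix $\Gamma=\Gamma(u)$ is invertible. So $j$ is surjective and $\sigma$ is regular at $0$. Let $V''=\ker j$, and let $\kappa=j^*\Gamma^{-1}$ be the inverse of the restriction of $j$ to $(V'')^\perp$.

\emph{Step 1: reduction to a space of fixed dimension.}
By Theorem \ref{t.form}(a), we may replace $\sigma$ by its Taylor polynomial of degree three. The map $\iota=j^*\Gamma^{-1/2}:\mathcal J\to V$ is an isometric embedding and $j=\Gamma^{1/2}\iota^*$. So this polynomial equals $\sigma'\iota^*$, where $\sigma'(z):\mathcal J\to\C^n$ is the cubic polynomial with coefficient matrix $\Gamma^{1/2}$. Theorem \ref{t.form}(b) now gives
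\begin{equation}\label{dec}
S_\sigma(0)=\omega\otimes\Id_{V''}+\kappa S^\flat\kappa^*,\qquad
S^\flat:=jS_\sigma(0)j^*=\Gamma^{1/2}S_{\sigma'}(0)\Gamma^{1/2}.
\end{equation}
Thus $S^\flat=S^\flat(\Gamma,t)$ depends only on $\Gamma$ and $t$. It is defined and continuous for $\Gamma>0$ and $t\geq0$.

Let $A=T_0^*\C^n$, so that $\mathcal J=\C^n\oplus(A\otimes\C^n)\oplus\mathcal J_{\geq2}$. We regard $S^\flat$ as the Hermitian operator on $A\otimes\mathcal J$ with blocks $S^\flat_{k\bar l}$. Under this identification, the form $(\sq\,a\wedge\bar a)\otimes yy^*$ becomes $(a\otimes y)(a\otimes y)^*$. The two equations \eqref{support} say that the range of $S^\flat$ lies in
\[
\mathcal K=(S^2A\otimes\C^n)\oplus(A\otimes\mathcal J_{\geq2}).
\]
So $S^\flat$ takes its values in the fixed vector space $\operatorname{Herm}(\mathcal K)$ of Hermitian operators on $\mathcal K$.

\emph{Step 2: the value at $(\Gamma_0,0)$.}
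Take $\sigma=\mathrm{ev}$ with $d\geq3$. Theorem \ref{t.form}(c) and \eqref{model} give
\[
S^\flat(\Gamma_t,t)=\big((\Id+\mathsf s)\otimes\Id_{\C^n}\big)\oplus\big(\Id_A\otimes\Gamma_t|_{\mathcal J_{\geq2}}\big),
\]
where $\mathsf s$ exchanges the factors of $A\otimes A$. By continuity the same formula holds for $t=0$.

For $a\in A$, $q\in\C^n$ and $y\in\mathcal J_{\geq2}$, put
\[
w(a,q,y)=a\otimes(0,\,a\otimes q,\,y)\in\mathcal K .
\]
These vectors span $\mathcal K$. Let $a,q,y$ be independent centred complex Gaussian vectors with covariances $\Id$, $\Id$ and $\Gamma_0|_{\mathcal J_{\geq2}}$. Since $\mathbb E[(a\otimes a)(a\otimes a)^*]=\Id+\mathsf s$, we obtain
\begin{equation}\label{gauss}
S^\flat(\Gamma_0,0)=\mathbb E[ww^*].
\end{equation}

\emph{Step 3: this value is an interior point.}
Let $\mathcal C\subset\operatorname{Herm}(\mathcal K)$ be the convex cone of finite sums of operators $ww^*$, with $w=w(a,q,y)$. Suppose that \eqref{gauss} is not in the interior of $\mathcal C$. Then there is a nonzero Hermitian form $\mathcal B$ on $\mathcal K$ with $\mathcal B(w,w)\geq0$ for all $(a,q,y)$ and $\mathbb E[\mathcal B(w,w)]\leq0$. The Gaussian measure has full support, so $\mathcal B(w,w)$ vanishes identically.

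The vector $w$ is a holomorphic polynomial in $(a,q,y)$. By polarization, $\mathcal B(w,w')=0$ for any two such vectors $w,w'$. Hence $\mathcal B=0$, a contradiction. We may therefore choose $\delta$, depending only on $n$, so that $S^\flat(\Gamma,t)$ is interior to $\mathcal C$ under the hypotheses of the lemma.

\emph{Step 4: conclusion.}
For $a\neq0$ the pair $(a,\kappa(0,a\otimes q,y))$ is admissible. So $T\mapsto\kappa T\kappa^*$ maps $\mathcal C$ to finite sums of forms of admissible pairs.

Let $(a,f)$ be admissible, and write $f=f'+f''$ with $f'=\kappa jf$ and $f''\in V''$. By Step 3, $\kappa S^\flat\kappa^*-2\varepsilon[a,f']$ is such a sum for small $\varepsilon>0$. Next, $\omega\otimes\Id_{V''}=\sum[a_k,f_l]$ for any orthonormal bases $(a_k)$ of $A$ and $(f_l)$ of $V''$, and all these pairs are admissible. Choosing the bases to contain multiples of $a$ and $f''$, we see that $\omega\otimes\Id_{V''}-2\varepsilon[a,f'']$ is also such a sum. Finally, $(a,f'-f'')$ is admissible and
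\[
2[a,f']+2[a,f'']=[a,f]+[a,f'-f''] .
\]
Together with \eqref{dec}, this proves the lemma.
\end{proof}

We now take $V=\C^N$ and
\begin{equation}\label{random}
\sigma=N^{-1/2}(\mathbf p_1,\dots,\mathbf p_N),
\end{equation}
where the $\mathbf p_i$ are independent standard complex Gaussian vectors in $\mathcal W$.

\begin{thm}\label{t.random}
There are constants $C,c>0$, depending only on $n$, such that the following holds for $d\geq2$ and $C\log d\leq N\leq d+1$. With probability at least $1-e^{-cN}$, the map \eqref{random} is regular and $S_\sigma$ is positive at every point of $\PP^n$.
\end{thm}
\begin{proof}
Below, $C_1,C_2,c_1$ denote positive constants depending only on $n$. Since $d\geq C\log2-1$, we have $1/d\leq\delta$ and $\|\Gamma_{1/d}-\Gamma_0\|\leq\delta/2$ once $C$ is large. By Lemma \ref{l.local}, it suffices that each entry $\phi(u)$ of $\Gamma(u)-\Gamma_{1/d}$ satisfy
\[
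\sup_{u\in U(n+1)}|\phi(u)|\leq2\delta',\qquad \delta'=\frac{\delta}{4\dim\mathcal J}.
\]

Fix $u$. We have $\mathbb E\,\Gamma(u)=\Gamma_{1/d}$. Hence $\phi(u)$ is the average of $N$ independent copies of $\zeta\bar\zeta'-\mathbb E[\zeta\bar\zeta']$, where $\zeta,\zeta'$ are centred Gaussian variables of variance at most one. By Bernstein's inequality for sub-exponential variables \cite[\S2.8]{Ve},
\begin{equation}\label{tail}
\operatorname{Prob}\big(|\phi(u)|>\delta'\big)\leq C_1e^{-c_1N}.
\end{equation}

The function $\phi$ is a polynomial of degree at most $d$ in the entries of $u$ and at most $d$ in their conjugates. So for a skew-Hermitian matrix $Z$, the function $s\mapsto\phi(ue^{sZ})$ is an exponential sum with real frequencies of size at most $2d\|Z\|$. By Bernstein's inequality for functions of exponential type \cite[Ch.~11]{Bo}, its derivative is bounded by $2d\|Z\|\sup|\phi|$.

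Choose a set $\mathcal N\subset U(n+1)$ with at most $(C_2d)^{(n+1)^2}$ elements, such that every unitary matrix is of the form $ue^Z$ with $u\in\mathcal N$ and $\|Z\|\leq1/(4d)$. Then $\sup|\phi|\leq\max_{\mathcal N}|\phi|+\frac12\sup|\phi|$, so $\sup|\phi|\leq2\max_{\mathcal N}|\phi|$. By \eqref{tail}, the probability of failure is at most
\[
(\dim\mathcal J)^2\,(C_2d)^{(n+1)^2}\,C_1e^{-c_1N}.
\]
This is at most $e^{-c_1N/2}$ when $N\geq C\log d$ and $C$ is large.
\end{proof}

\section{Rigidity of semipositive metrics}

We first show that a metric on $F$ is determined by a constant form as soon as its connection agrees with the trivial one on $\ker\theta$. This is a local statement. It is in the tradition of Allendoerfer's theorem \cite{Al} that, for a sufficiently nondegenerate second fundamental form, the Gauss equation implies the other structure equations.

\begin{lemma}\label{l.rigid}
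Let $\sigma:V\to Q$ be regular on a connected manifold $\Omega$ of dimension $n\geq2$. Let $g$ be a Hermitian metric on $F$ whose tensor $\tau$ vanishes on $\ker(\theta:T\Omega\otimes F\to Q)$. Then $g$ is the restriction of a constant Hermitian form on $V$.
\end{lemma}
\begin{proof}
As $\theta$ is surjective, $\tau=\lambda\theta$ for a smooth map $\lambda:Q\to V$ with $\sigma\lambda=\Id$. Thus $V=F\oplus\lambda(Q)$, and every smooth section $f$ of $F$ satisfies
\begin{equation}\label{df}
df=\nabla f+\lambda\theta f,\qquad \theta=\sum\theta_k\,dz^k .
\end{equation}
For a section $q$ of $Q$, let $bq$ be the $F$-component of $d(\lambda q)$. This defines a $\operatorname{Hom}(Q,F)$-valued one-form $b=\sum b_k\,dz^k+\sum b_{\bar l}\,d\bar z^l$. The $F$-component of $d^2f=0$ reads $R=-b\wedge\theta$.

The $(2,0)$-part of this equation is $b_k\theta_l=b_l\theta_k$. By regularity the vectors $\theta_1f,\dots,\theta_nf$ can be prescribed freely. Since $n\geq2$, it follows that $b_k=0$ for all $k$.

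The $(1,1)$-part is $R_{k\bar l}=b_{\bar l}\theta_k$. The Hermitian symmetry of $R$ therefore gives
\begin{equation}\label{sym}
g(b_{\bar l}\theta_kf,f')=g(f,b_{\bar k}\theta_lf')\qquad(f,f'\in F).
\end{equation}
The right side vanishes when $\theta_lf'=0$, and $\theta_k,\theta_l$ are surjective. Hence there are unique sesquilinear forms $H_l$ on $Q$ with
\begin{equation}\label{H}
g(b_{\bar l}q,f')=-H_l(q,\theta_lf').
\end{equation}
Now \eqref{sym} says that $H_l(q,q')=\overline{H_k(q',q)}$ for all $k,l$. So all the $H_l$ equal one Hermitian form $H$. It is characterized by $R(\xi,f)=-H(\theta(\xi,f),\theta(\xi,f))$, and is therefore smooth and globally defined.

Define a smooth family of Hermitian forms on $V$ by
\[
G_0(f+\lambda q,\,f'+\lambda q')=g(f,f')+H(q,q').
\]
For local sections $f,f'$ of $F$ and $q$ of $Q$, equations \eqref{df} and \eqref{H} give
\begin{align*}
(dG_0)(f,f')&=d\,g(f,f')-g(\nabla f,f')-g(f,\nabla f')=0,\\
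(dG_0)(\lambda q,f')&=-\sum_l\big(g(b_{\bar l}q,f')+H(q,\theta_lf')\big)\,d\bar z^l=0.
\end{align*}
So the one-form $(dG_0)(v,f')$ vanishes for every constant $v\in V$ and every section $f'$ of $F$. Taking its exterior derivative and using \eqref{df} again, we get
\[
\sum_l(dG_0)(v,\lambda\theta_lf')\wedge d\bar z^l=0 .
\]
By regularity, $(dG_0)(v,\lambda q)\wedge d\bar z^l=0$ for all $q$ and all $l$. As $n\geq2$, this forces $(dG_0)(v,\lambda q)=0$. Hence $dG_0=0$.
\end{proof}

\begin{thm}\label{t.rigid}
Let $n\geq2$. Suppose that $\sigma:V\to\OO_{\PP^n}(d)^{\oplus n}$ is regular and that $S_\sigma$ is positive at every point. Let $p:X\to\PP^n$ be a finite surjective morphism from a projective manifold. Then the Griffiths seminegative metrics on $p^*F$ are exactly the restrictions of the constant positive definite Hermitian forms on $V$.
\end{thm}
\begin{proof}
Such restrictions are seminegative, since they are induced on a subbundle of a flat bundle. Conversely, let $g$ be a seminegative metric on $p^*F$. We pull back $\sigma$, $F$, $Q$ and $S_\sigma$ to $X$ without changing the notation. The set $\Omega\subset X$ where $p$ is a local biholomorphism is open, dense and connected. On it, $\sigma$ is regular and $S_\sigma$ is positive.

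Choose $G$ as in Lemma \ref{l.levi}, and a K\"ahler form $\eta$ on $X$. Since $S_\sigma$ is closed, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_X\tr\big(\sq\,\p\bp G\wedge S_\sigma\big)\wedge\eta^{n-2}=0 .
\end{equation}
Let $(a,f)$ be admissible at $x\in\Omega$, and let $\xi_1,\dots,\xi_{n-1}$ be an $\eta$-orthonormal basis of $\ker a$. Then $\theta(\xi_i,f)=0$ for all $i$, so Lemma \ref{l.levi} yields
\begin{equation}\label{pair}
\tr\big(\sq\,\p\bp G\wedge[a,f]\big)\wedge\eta^{n-2}
=\frac{|a|_\eta^2}{n(n-1)}\sum_{i=1}^{n-1}\Big(|\tau(\xi_i,f)|_g^2-R(\xi_i,f)\Big)\,\eta^n .
\end{equation}
Each summand on the right is nonnegative. By Definition \ref{d.pos}, the integrand of \eqref{stokes} is nonnegative on $\Omega$, and at $x$ it dominates a positive multiple of \eqref{pair}. The integrand is continuous with integral zero, so it vanishes identically. We conclude that
\begin{equation}\label{van}
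\tau(\xi,f)=0\quad\text{whenever $(a,f)$ is admissible and $a(\xi)=0$.}
\end{equation}

The tensors $\xi\otimes f$ in \eqref{van} span $\ker\theta$ at each $x\in\Omega$. Indeed, $D\sigma:F_x\to T_x^*X\otimes Q_x$ is surjective; call its kernel $F'_x$. Since $n\geq2$, every $\xi$ is annihilated by some $a\neq0$, so the span contains $T_xX\otimes F'_x$. Modulo this subspace, it contains all $\xi\otimes a\otimes q$ with $a(\xi)=0$. These span the kernel of the contraction $T_xX\otimes T^*_xX\otimes Q_x\to Q_x$, as required.

By Lemma \ref{l.rigid}, $g$ is the restriction of a constant Hermitian form $G_0$ on $\Omega$, and hence on $X$ by continuity. Finally, any $n$ forms of degree $d$ on $\PP^n$ have a common zero. So every $v\neq0$ in $V$ lies in some fibre $F_x$, and $G_0(v,v)=g_x(v,v)>0$.
\end{proof}

We can now prove the result announced in the introduction.

\begin{thm}\label{main}
For every $n\geq2$ there are constants $C,c>0$ with the following property. Let $d\geq2$ and $C\log d\leq N\leq d+1$, and let $\sigma$ be the random map \eqref{random}. With probability at least $1-e^{-cN}$, the transpose of $\sigma$ defines an exact sequence of vector bundles \eqref{seq} such that, for every finite surjective morphism $p:X\to\PP^n$ from a projective manifold:
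\begin{enumerate}
\item $p^*E$ is ample and globally generated;
\item the Griffiths semipositive metrics on $p^*E$ are exactly the quotients of the constant Hermitian metrics on $\OO_X^{\oplus N}$;
\item none of these metrics is Griffiths positive at any point of $X$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{t.random}, with the stated probability $\sigma$ is regular and $S_\sigma$ is positive everywhere. The exceptional set of Lemma \ref{l.ample} has probability zero. Ampleness and global generation are preserved by finite pull-back, which gives (1). Statement (2) is the dual form of Theorem \ref{t.rigid}.

For the restriction of a constant metric to $p^*F$ we have $R(\xi,f)=-|\theta(\xi,f)|^2$, where $p^*Q$ carries the quotient metric. Regularity implies $N\geq n(n+1)$, so $r\geq n^2>n$. Hence for every tangent vector $\xi$ there is $f\neq0$ with $\theta(\xi,f)=0$. This proves (3).
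\end{proof}

\begin{cor}\label{cor}
For every $n\geq2$ there is $r_0(n)$ such that every projective manifold of dimension $n$ carries, for each $r\geq r_0(n)$, an ample and globally generated vector bundle of rank $r$ with no Griffiths positive Hermitian metric.
\end{cor}
\begin{proof}
Take $N=d=r+n$, which satisfies $C\log d\leq N$ for large $r$. A general linear projection gives a finite surjective morphism $X\to\PP^n$. Now apply Theorem \ref{main}.
\end{proof}

\begin{rem}
The rigidity is special to Hermitian metrics. Since $E$ is ample, Kobayashi's theorem \cite{Ko} provides a Finsler metric $G_1$ on $F$ which is strictly plurisubharmonic off the zero section. If $g$ is the restriction of a constant metric, then $g+\varepsilon G_1$ is also strictly plurisubharmonic there, and it is fibrewise strictly convex for small $\varepsilon>0$. So each of the rigid Hermitian metrics is a smooth limit of convex Finsler metrics of negative Kobayashi curvature.
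\end{rem}

\begin{rem}
The restriction $n\geq2$ is necessary by \cite{Um,CF}. The proof gives no useful value of $r_0(n)$, and it does not decide whether an ample and globally generated bundle of small rank, for instance of rank two, must be Griffiths positive.
\end{rem}

\end{document}
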